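# Bergman polynomials on domains with corners: interior asymptotics, a universal corner limit, and the distribution of zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotics of the area-orthogonal polynomials of a piecewise analytic Jordan domain without cusps inside the domain, across its boundary arcs, and at its corners. At a corner they converge, after rescaling, to an explicit entire function that depends only on the angle. It follows that the full sequence of zero distributions converges to the equilibrium measure if and only if the Riemann map has a boundary singularity. In particular, the zeros have a limit distribution for every polygon, and we identify it. We also show that a limit need not exist for a $C^\infty$ convex domain, and we improve the Andrievskii–Pritsker–Varga discrepancy bound for area measure on convex domains to the exact order $1/n$.

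## 1. Introduction

Let $G$ be a bounded Jordan domain with boundary $L$ and exterior $\Omega$. Let $\Phi:\Omega\to\{|w|>1\}$ be conformal with $\Phi(\infty)=\infty$ and $\gamma=\Phi'(\infty)>0$. Let $\varphi:G\to\mathbb D$ be conformal, and put $\Psi=\Phi^{-1}$, $\psi=\varphi^{-1}$.

The *Bergman polynomials* $p_n$ are orthonormal for area measure on $G$ and have positive leading coefficients. We write $\nu_n$ for the normalized zero counting measure of $p_n$, and $\mu$ for the equilibrium measure of $\overline G$. Convergence of measures is weak-$*$.

### Previous results

Eiermann and Stahl [ES] raised the problem of describing the zeros of $p_n$ for convex polygons, especially regular ones. The following is known.

* For the equilateral triangle and the square, the zeros lie on the segments joining the center to the vertices (Maymeskul–Saff [MS]).
* *Some subsequence* of $\nu_n$ tends to $\mu$ if and only if $\varphi$ has no analytic continuation to a neighborhood of $\overline G$ (Levin–Saff–Stylianopoulos [LSS]; see also [AB]).
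* The full sequence tends to $\mu$ if $G$ has an inward corner (Saff–Stylianopoulos [SS]). That argument does not apply to convex domains.
* For convex $G$, let $\tau_n$ be the balayage of $\nu_n$ onto $L$, and let $D_n=\sup|\tau_n(I)-\mu(I)|$ over subarcs $I\subset L$. Andrievskii, Pritsker and Varga [APV] proved $D_n\le C\sqrt{\log n/n}$, also for a class of weights.
* For piecewise analytic $L$ without cusps, Carleman's formula $p_{n-1}\sim\sqrt{n/\pi}\,\Phi^{n-1}\Phi'$ holds in $\Omega$ (Stylianopoulos [S1]), with error $O(1/n)$ (Beckermann–Stylianopoulos [BS]). Estimates on $L$ are in [S2].
* Miña-Díaz and Wennman [MW] obtained asymptotics across $L$ and inside $G$ for those domains with corners for which $\varphi$ continues analytically across all of $L$.

To my knowledge, no interior asymptotic formula was known for general polygons, and convergence of $\nu_n$ was open even for the regular pentagon.

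### New results

We call $G$ *piecewise analytic* if $L$ consists of finitely many regular analytic arcs, analytic also at their endpoints, which meet at corners $z_1,\dots,z_q$ with interior angles $\pi\alpha_j$, $0<\alpha_j<2$. The value $\alpha_j=1$ is allowed. A corner is *singular* if $\varphi$ does not continue analytically to it. This is always so when $1/\alpha_j\notin\mathbb N$.

**Theorem 1.** *For piecewise analytic $G$, the full sequence $\nu_n$ tends to $\mu$ if and only if $G$ has a singular corner.*

*For every polygon, $\nu_n$ converges. The limit is $\mu$ unless $G$ is a rectangle or a triangle with angles $(\frac\pi3,\frac\pi3,\frac\pi3)$, $(\frac\pi2,\frac\pi4,\frac\pi4)$ or $(\frac\pi2,\frac\pi3,\frac\pi6)$. In these cases it is $\frac1{2\pi}\Delta U$, where $U=\log|\Phi|$ in $\Omega$, $U=-\min_i\log|\Phi\circ\sigma_i|$ in $G$, and the $\sigma_i$ are the reflections in the sides.*

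This follows from strong asymptotics. Put
$$\lambda_j=2-\alpha_j,\qquad \omega_j=\Phi(z_j),\qquad a_j=\varphi(z_j).$$
Define $A_j\in\mathbb C\setminus\{0\}$ and $\kappa_j>0$ by
$$\Psi(\omega_je^{t})-z_j\sim A_jt^{\lambda_j},\qquad 1-\varphi(z_j-A_jt)/a_j\sim\kappa_jt^{1/\alpha_j}\qquad(t\downarrow0).$$
For $0<\alpha<2$, with $\lambda=2-\alpha$ and $\Lambda=\alpha^\alpha\lambda^\lambda$, set
$$E_\alpha(x)=\sqrt{\frac\lambda\alpha}\,\sum_{k=0}^\infty\frac{\Gamma(1+\alpha k)}{(k!)^2}\Big(\frac x\Lambda\Big)^k .$$

**Theorem 2 (corner limit).** *At every corner of a piecewise analytic domain, locally uniformly for $x\in\mathbb C$,*
$$p_{n-1}\Big(z_j+\frac{A_jx}{n^{\lambda_j}}\Big)=\frac{\omega_j^n\,n^{\lambda_j-1/2}}{\sqrt\pi\,A_j}\big(E_{\alpha_j}'(x)+o(1)\big).$$

For the square with vertices $\pm1,\pm i$, this gives $p_{n-1}(1)/n\to\gamma/2=0.599\ldots$. The values for $n=2,3,4,5$ are $0.612,\ 0.598,\ 0.604,\ 0.601$.

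Lemma 9 below attaches numbers $s_j\ge1/\alpha_j$ and $b_j\ne0$ to each singular corner. When $1/\alpha_j\notin\mathbb N$, they are
$$s_j=1/\alpha_j,\qquad b_j=\kappa_j\sin(\pi/\alpha_j).$$
Let $\beta$ be the minimum of $\lambda_js_j$ over the singular corners, and let $J$ be the set of indices attaining it. Put
$$c_j=\frac{b_j}{\pi}\sqrt{\alpha_j\lambda_j}\,\Lambda_j^{s_j}\frac{\Gamma(1+s_j)^2}{\Gamma(1+\alpha_js_j)}\neq0,\qquad R_n(z)=\varphi'(z)\sum_{j\in J}\frac{c_j\,a_j\,\omega_j^n}{(a_j-\varphi(z))^2}.$$

**Theorem 3 (interior and boundary asymptotics).** *Let $G$ be piecewise analytic with a singular corner.*

*(a) Locally uniformly in $G$,*
$$p_{n-1}=\pi^{-1/2}n^{-\beta-1/2}\big(R_n+o(1)\big).$$

*(b) Every point of $L$ other than a corner has a neighborhood in which, uniformly and with holomorphic error terms,*
$$p_{n-1}=\sqrt{n/\pi}\;\Phi^{n-1}\Phi'\,\big(1+O(1/n)\big)+\pi^{-1/2}n^{-\beta-1/2}\big(R_n+o(1)\big).$$

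**Corollary 4.** *Under the same hypotheses:*

*(i) Each compact subset of $G$ contains at most $2|J|-2$ zeros of $p_n$ for large $n$.*

*(ii) Suppose that $R_n\to R$ along a subsequence, and that $R(z_*)\ne0$ at a non-corner point $z_*\in L$. Along this subsequence, the zeros of $p_{n-1}$ in a fixed neighborhood of $z_*$ are the solutions of $\Phi_n^{\,n}=n^{-\beta-1}$, where $\Phi_n=\Phi\cdot(1+O(1/n))$ is conformal. Thus they are simple, asymptotically equally spaced in $\arg\Phi$, and satisfy*
$$1-|\Phi|=\frac{(\beta+1)\log n+O(1)}n .$$

*(iii) Let $G$ be the polygon with vertices at the $q$-th roots of unity, $q\ge5$, with $\varphi(0)=0<\varphi'(0)$. Then $\beta+1=2q/(q-2)$. Let $n\to\infty$ with $n\equiv l\pmod q$, $1\le l\le q$. Exactly $l-1$ zeros of $p_{n-1}$ tend to $0$. If $l<q/2$, another $q$ zeros tend to the solutions of $\varphi^q=-l/(q-l)$. All other zeros tend to $L$.*

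The last two results concern general convex domains.

**Theorem 5.** *For every bounded convex domain, uniformly in $\Omega$,*
$$p_{n-1}=\sqrt{n/\pi}\;\Phi^{n-1}\Phi'\Big(1+O\Big(\frac{|\Phi|}{n(|\Phi|-1)}\Big)\Big),\tag{1.1}$$
*and $D_n\le C/n$. Unless $G$ is a disk, also $D_n\ge c/n$ for large $n$, with $c>0$.*

**Theorem 6.** *There are convex domains with $C^\infty$ boundary of positive curvature for which $\nu_n$ does not converge.*

Cusps and weights are not treated here.

### Method

We write a primitive of $p_{n-1}$ as an exact Cauchy integral, taken through the conformal welding, of the solution of a dual extremal problem. This extends the series representation of [MW] beyond analytic weldings. Our coefficient bounds parallel those of [BS].

At a singular corner the first term of the series no longer dominates. We find the sum by solving a Wiener–Hopf problem in Mellin variables. Corner contributions to the related Grunsky determinant were computed in [JV]. The picture in Corollary 4 resembles those known for Faber polynomials [Mi] and for singular weights on the circle [MMS].

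Throughout, $C$ and $c$ are positive constants independent of $n$. In Sections 2 and 3, $G$ is either convex or piecewise analytic. It is then a Lipschitz domain, and $L$ is a quasicircle.

## 2. A dual extremal problem

Let $\mathcal H$ be the space of functions $f=\sum f_kw^k$ on the unit circle $\mathbb T$, modulo constants, with $\|f\|^2=\sum|k||f_k|^2<\infty$. Write $\langle\cdot,\cdot\rangle$ for its inner product, and $f_\pm\in\mathcal H_\pm$ for the parts of $f$ with positive and negative frequencies. Put
$$[f,g]=\sum_k kf_k\overline{g_k}=\langle f_+,g_+\rangle-\langle f_-,g_-\rangle .$$

The welding $h=\varphi\circ\Psi:\mathbb T\to\mathbb T$ is quasisymmetric and preserves orientation. Hence $Wf=f\circ h^{-1}$ is a bounded invertible operator on $\mathcal H$ that preserves $[\cdot,\cdot]$; see [NS]. For $f\in\mathcal H_+$ let $Tf=(Wf)_-$. Then
$$\langle(Wf)_+,(Wg)_+\rangle=\langle f,g\rangle+\langle Tf,Tg\rangle\qquad(f,g\in\mathcal H_+).\tag{2.1}$$

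Let
$$g_n(w)=w^n+\sum_{k>n}g_{n,k}w^k$$
minimize $\|(Wg)_+\|^2=\|g\|^2+\|Tg\|^2$ among elements of $\mathcal H_+$ of this form. Let $M_n$ be the minimum. Comparison with $w^n$ gives
$$n\le M_n\le n+\|Tw^n\|^2,\qquad \|Tg_n\|\le\|Tw^n\|.\tag{2.2}$$

Define $P_n=(Wg_n)_+\circ\varphi$, a holomorphic function in $G$ determined up to an additive constant. Put
$$u=\sum u_kw^k=W^{-1}(Wg_n)_+=g_n-W^{-1}Tg_n .$$
For $k\ge1$ we have $ku_k=[u,w^k]=\langle(Wg_n)_+,(Ww^k)_+\rangle$. By (2.1),
$$ku_k=\langle g_n,w^k\rangle+\langle Tg_n,Tw^k\rangle .\tag{2.3}$$
Minimality gives $u_k=0$ for $k>n$, and then $nu_n=M_n$.

**Lemma 7.** *$P_n$ is a polynomial of degree $n$, $P_n\circ\Psi=u$, and $p_{n-1}=P_n'/\sqrt{\pi M_n}$.*

*Proof.* Choose a polynomial $Q$ of degree $n$ with $(Q\circ\Psi)_+=u_+$. Its leading coefficient is $\gamma^nM_n/n>0$. The function $f=u-Q\circ\Psi$ lies in $\mathcal H_-$, while $Wf=(Wg_n)_+-Q\circ\psi$ lies in $\mathcal H_+$. Thus
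$$-\|f\|^2=[f,f]=[Wf,Wf]=\|Wf\|^2 .$$
So $f=0$, and $P_n=Q$ up to a constant.

For any polynomial $V$ of degree less than $n$,
$$\frac1\pi\int_GP_n'\overline{V'}\,dA=[Wg_n,V\circ\psi]=[g_n,V\circ\Psi]=0 .$$
Finally, $\int_G|P_n'|^2dA=\pi M_n$. ∎

## 3. The basic estimate

**Lemma 8.** $\sup_n\|Tw^n\|<\infty$.

*Proof.* Let $N(w)=1+w\Psi''(w)/\Psi'(w)$. In both classes of domains the tangent direction of $L$ has bounded variation, and $\arg\Psi'$ is a bounded harmonic function with boundary values of bounded variation. The Laurent coefficients of $N$ are therefore bounded. Parseval's identity gives
$$\int_0^{2\pi}|N(e^{\delta+i\theta})|^2d\theta\le C/\delta\qquad(0<\delta\le1).\tag{3.1}$$

Suppose that $F\in C(\overline G)$ has finite Dirichlet integral and equals $\Phi^n$ on $L$. By Stokes' formula,
$$\int_{\mathbb D}\bar\partial(F\circ\psi)\,\zeta^{k-1}dA=\pi\,(Ww^n)_{-k}\qquad(k\ge1).$$
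Bessel's inequality and conformal invariance give
$$\pi\|Tw^n\|^2\le\int_G|\bar\partial F|^2dA .\tag{3.2}$$
We construct $F$ so that the right side is bounded.

Let $z\mapsto z^*$ be a bi-Lipschitz reflection in $L$, defined near $L$. One is obtained by reflecting along the flow of a smooth transversal vector field. Put $\ell=\log\Phi$. For $z\in G$ near $L$, write
$$w=\Phi(z^*)=e^{\delta+i\theta},\qquad v=(z-z^*)\ell'(z^*).$$
By Koebe's theorem, $|z-z^*|$ and $\operatorname{dist}(z,L)$ are comparable to $\delta/|\ell'(z^*)|$. In particular $|v|\le C\delta$. Fix $c_0>0$ with $\operatorname{dist}(z,L)\ge2c_0\delta/|\ell'(z^*)|$. Set
$$\tilde\ell(z)=\min(\delta+\operatorname{Re}v,\,-c_0\delta)+i(\theta+\operatorname{Im}v),\qquad F=\chi e^{n\tilde\ell},$$
where $\chi$ is a fixed smooth cutoff, supported close to $L$ and equal to $1$ near $L$.

We have $\ell''(z^*)=-N(w)\ell'(z^*)^2$ and $|N(w)|\le C/\delta$. Hence $|\nabla\tilde\ell|\le C|\ell'(z^*)|$ almost everywhere, and $F$ is admissible in (3.2).

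Call $z$, and the corresponding $w$, *good* if $\delta+\operatorname{Re}v<-c_0\delta$, and *bad* otherwise. On the open good set, $\tilde\ell=\ell(z^*)+(z-z^*)\ell'(z^*)$, so
$$|\bar\partial\tilde\ell|=|(z-z^*)\ell''(z^*)\,\bar\partial z^*|\le C\delta|N(w)||\ell'(z^*)| .$$
Changing variables from $z$ to $(\delta,\theta)$, we obtain
$$\int_G|\bar\partial F|^2dA\le C+Cn^2\iint e^{-2c_0n\delta}\big(\delta^2|N|^2+\mathbf 1_{\rm bad}\big)\,d\theta\,d\delta .\tag{3.3}$$

To estimate the bad set, let
$$B_R(w)=\{w':\ \delta/R\le\log|w'|\le R\delta,\ |\arg(w'/w)|\le R\delta\}.$$
We claim that there is $R$ such that $w$ is good whenever $\delta<R^{-2}$ and $\delta|N|\le1/R$ on $B_R(w)$.

Otherwise take bad points satisfying these conditions with $R\to\infty$, and consider
$$\widetilde\Psi(\tau)=\frac{\Psi(we^{\delta\tau})-z^*}{\delta\,w\Psi'(w)},\qquad \operatorname{Re}\tau>-1 .$$
These maps satisfy $\widetilde\Psi(0)=0$, $\widetilde\Psi'(0)=1$ and $\widetilde\Psi''/\widetilde\Psi'=\delta N(we^{\delta\tau})$. They therefore converge locally uniformly to the identity, and their images eventually contain any given compact subset of $\{\operatorname{Re}\tau>-1\}$. But the image of $\widetilde\Psi$ omits the open disk of radius $2c_0$ about $v/\delta$, and $v/\delta$ stays bounded. Hence $\limsup\operatorname{Re}v/\delta\le-1-2c_0$, contradicting badness. This proves the claim.

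By the claim and the sub-mean value inequality, $\int_{B_{2R}(w)}|N|^2dA\ge c$ at every bad $w$ with $\delta$ small. Integrate this in $\theta$ and use (3.1). For fixed $\delta$, the bad values of $\theta$ have measure at most
$$C\delta\int_{\delta/2R}^{2R\delta}\frac{d\delta'}{\delta'}\le C\delta .$$
Thus (3.3) is at most $C+Cn^2\int_0^\infty\delta e^{-2c_0n\delta}d\delta\le C$. ∎

Lemma 8, together with (2.2) and (2.3), yields
$$M_n=n+O(1),\qquad |g_{n,k}|\le C/k,\qquad |ku_k|\le C\ \ (1\le k<n),\qquad\|u_-\|\le C .\tag{3.4}$$
Sum the series for $wu'(w)$ in $|w|>1$, using Cauchy–Schwarz for the negative frequencies. This gives
$$P_n'=n\Phi^{n-1}\Phi'\Big(1+O\Big(\frac{|\Phi|}{n(|\Phi|-1)}\Big)\Big)\quad\text{in }\Omega,\tag{3.5}$$
which proves (1.1). The bound on $g_{n,k}$ also gives
$$g_n'(w)=nw^{n-1}\Big(1+O\Big(\frac1{n(1-|w|)}\Big)\Big)\qquad(|w|<1),\tag{3.6}$$
$$|g_n(\omega e^{-t/n})|\le Ce^{-\operatorname{Re}t}\Big(1+\log^+\frac1{\operatorname{Re}t}\Big)\qquad(|\omega|=1,\ \operatorname{Re}t>0).\tag{3.7}$$

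## 4. The welding near a corner

In Sections 4–7, $G$ is piecewise analytic. Fix a corner, call it $z_0$, and drop the index from its data. Put
$$Y(\tau)=\frac{\Psi(\omega e^\tau)-z_0}{A},\qquad X(\xi)=-\log\frac{\varphi(z_0-A\xi)}{a},$$
initially for small positive $\tau$ and $\xi$.

We use Lehman's theorem [Le] on conformal maps at a corner between analytic arcs. It states that $X$ and $Y$ continue analytically to every sector of finite opening and sufficiently small radius on the Riemann surface of the logarithm, and that there
$$Y(\tau)=\tau^\lambda(1+o(1)),\qquad X(\xi)=\kappa\xi^{1/\alpha}(1+o(1)).\tag{4.1}$$
By Cauchy's estimates, such relations may be differentiated.

The continuation of $h$ from the arc $\{\omega e^{-t}:\arg t=\mp\pi/2\}$ is $h(\omega e^{-t})=ae^{-H_\pm(t)}$, where
$$H_\pm(t)=X\big(e^{\mp i\pi}Y(e^{\pm i\pi}t)\big)=-\kappa e^{\pm i\pi/\alpha}t^{\lambda/\alpha}(1+o(1)).\tag{4.2}$$
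The sign $+$ belongs to the arc following $\omega$ counterclockwise.

**Lemma 9.** *At a nonsingular corner, $H_+=H_-$. At a singular corner there are $b\ne0$ and a real $s\ge1/\alpha$ such that*
$$H_+(t)-H_-(t)=-2ib\,t^{\lambda s}(1+o(1))\qquad(t\to0,\ |\arg t|\le\pi/4).$$
*If $1/\alpha\notin\mathbb N$, then $s=1/\alpha$ and $b=\kappa\sin(\pi/\alpha)$.*

*Proof.* For $1/\alpha\notin\mathbb N$ this is (4.2). Let $\alpha=1/m$ with $m\in\mathbb N$.

The function $H_\pm$ is purely imaginary on $\arg t=\mp\pi/2$. Reflection in these rays gives
$$H_+(t)-H_-(t)=\overline{X(e^{i\pi}Y(\bar t))-X(e^{-i\pi}Y(\bar t))}.\tag{4.3}$$
At a nonsingular corner $X$ is single-valued, so this vanishes.

Let $\sigma_\pm$ be the Schwarz reflections in the two boundary arcs, in the coordinate $\xi$. Lift them so that $\arg\sigma_\pm(\xi)=\pm\pi\alpha-\arg\xi+o(1)$. Then $X\circ\sigma_\pm=-\overline X$. Moreover,
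$$(\sigma_+\circ\sigma_-)^{\circ m}=e^{2\pi i}F,$$
where $F(\xi)=\xi+O(\xi^2)$ is a single-valued holomorphic germ. Hence $X(e^{2\pi i}\xi)=X(F^{-1}(\xi))$.

If $F$ is the identity, then $X$ is single-valued and bounded, so the corner is nonsingular. Otherwise $F^{-1}(\xi)=\xi+d\xi^{k+1}+\cdots$ with $d\neq0$ and $k\ge1$. Then
$$X(e^{2\pi i}\xi)-X(\xi)=m\kappa d\,\xi^{m+k}(1+o(1)).$$
By (4.3), the lemma holds with $s=m+k$. ∎

For $r<1$ close to $1$, let $\mathcal A$ be the annulus $r<|w|<1$ cut along the radii through the points $\omega_j$. The two edges of each cut are regarded as distinct. The welding continues analytically from $\mathbb T$ to $\mathcal A$, continuously up to the boundary. By (4.2),
$$h'(w)=O(|w-\omega_j|^{\lambda_j/\alpha_j-1})\ \text{ near }\omega_j,\qquad \lim_{r\to1}\sup_{\mathcal A}|h(w)-h(w/|w|)|=0 .\tag{4.4}$$

We fix the additive constant in $P_n$ by writing the projection $(Wg_n)_+$ as a Cauchy integral:
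$$P_n(z)=\frac1{2\pi i}\int_{\mathbb T}\frac{g_n(w)\,dh(w)}{h(w)-\varphi(z)},\qquad z\in G.\tag{4.5}$$
This formula, and the contour deformations below, are justified by applying them first to the Taylor polynomials of $g_n$. These converge in $\mathcal H$. By (3.4) and Hausdorff–Young they also converge in every $L^p(\mathbb T)$, $p<\infty$, while $h'\in L^{p'}(\mathbb T)$ for some $p'>1$. Inside the disk they are dominated by $C(1+\log\frac1{1-|w|})$.

## 5. The corner limit

Keep the corner $z_0$ fixed, and put
$$f_n(x)=\omega^{-n}P_n(z_0+Axn^{-\lambda}),\qquad \hat g_n(t)=\omega^{-n}g_n(\omega e^{-t/n}).$$

**Proposition 10.** *We have $f_n\to E_\alpha$ locally uniformly in $\mathbb C$. For every $s$ with $\operatorname{Re}s>0$,*
$$\int_0^\infty\hat g_n(t)\,t^{\lambda s-1}dt\ \longrightarrow\ m_0(s):=\frac{\Lambda^s\,\Gamma(s)^2}{\sqrt{\alpha\lambda}\;\Gamma(\alpha s)}.$$

Theorem 2 follows by differentiation, using Lemma 7 and $M_n\sim n$.

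*Proof.* By (3.7) and Montel's theorem, it suffices to prove both statements along a subsequence on which $\hat g_n\to\hat g$ locally uniformly in $\operatorname{Re}t>0$. By dominated convergence, the integrals then converge to
$$m(s)=\int_0^\infty\hat g(t)\,t^{\lambda s-1}dt,$$
which is holomorphic in $\operatorname{Re}s>0$. The $n$-th integral equals
$$\Gamma(\lambda s)\Big(1+\sum_{k>n}g_{n,k}\,\omega^{k-n}(n/k)^{\lambda s}\Big).$$
Hence (3.4) gives
$$|m(s)/\Gamma(\lambda s)-1|\le C/\operatorname{Re}s.\tag{5.1}$$

*Step 1: growth.* Let $L_n=\{|\Phi|=e^{1/n}\}$ and $y_n=\Psi(\omega e^{2/n})$. By (3.5) and (4.1), on $L_n$ we have
$$|P_n'(z)|\prod_j|z-z_j|\le Cn|\Phi(z)-\omega|,\qquad |z-y_n|\ge c|\Phi(z)-\omega|^\lambda .$$
The second inequality uses that $|1-(2/\tau)^\lambda|$ is bounded below on $\operatorname{Re}\tau=1$.

The function $P_n'(z)(z-y_n)^{-1/\lambda}\prod_j(z-z_j)$ is holomorphic inside $L_n$. It is therefore $O(n)$ there, by the maximum principle. Outside $L_n$ we apply (3.5) and (4.1) directly. Together these show that, for $x$ in any fixed compact set and $n$ large,
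$$|xf_n'(x)|\le C(1+|x|)^{1/\lambda}\exp(|x|^{1/\lambda}),\tag{5.2}$$
with $C$ independent of the compact set.

*Step 2: an integral identity.* Fix $\rho>0$. We have
$$\varphi(z_0-A\rho n^{-\lambda})=ae^{-X_n},\qquad X_n=\kappa\rho^{1/\alpha}n^{-\lambda/\alpha}(1+o(1)).$$
Choose $\varepsilon>0$ with $\max(\varepsilon,\varepsilon\lambda/\alpha)<\pi/4$. Let $\ell_\pm$ be the rays $\arg t=\mp(\pi/2-\varepsilon)$, oriented outward. Remove from $\mathcal A$ the wedge between the curves $\omega e^{-t}$, $t\in\ell_\pm$.

In the two remaining sectors near $\omega$, (4.2) shows that $\arg H_\pm$ is within $\pi/3$ of $\mp\pi/2$. So for large $n$,
$$|H_\pm-X_n|\ge c(|H_\pm|+|X_n|).$$
Away from $\omega$, the function $h$ stays away from $a$ if $r$ is close to $1$, by (4.4). We may therefore move the contour in (4.5) across what remains of $\mathcal A$.

By (3.7) and (4.4), the contribution of everything except the two sides of the wedge tends to zero. On those sides the kernel is $dH_\pm/(e^{H_\pm-X_n}-1)$. After $t$ is replaced by $t/n$, it is bounded by
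$$\frac{C|t|^{\lambda/\alpha-1}|dt|}{|t|^{\lambda/\alpha}+\rho^{1/\alpha}}.$$
By (3.7) and dominated convergence, $f_n(-\rho)$ tends to
$$f(-\rho)=\sum_\pm\frac{\pm1}{2\pi i}\int_{\ell_\pm}\frac{\hat g(t)\,dv_\pm(t)}{v_\pm(t)+\rho^{1/\alpha}},\qquad v_\pm(t)=e^{\pm i\pi/\alpha}t^{\lambda/\alpha}.\tag{5.3}$$
On $\ell_\pm$ we have $\arg v_\pm=\pm(\pi/2+\varepsilon\lambda/\alpha)\in(-\pi,\pi)$.

By (5.2) and Vitali's theorem, $f_n$ converges locally uniformly to an entire function $f$. It satisfies
$$|f(x)|\le C(1+|x|)^C\exp(|x|^{1/\lambda}),\qquad f(-\rho)=O(\rho^{-1/\alpha})\quad(\rho\to+\infty).\tag{5.4}$$

*Step 3: Mellin transform.* For $0<\operatorname{Re}s<1/\alpha$ and $|\arg v|<\pi$,
$$\int_0^\infty\frac{\rho^{s-1}d\rho}{v+\rho^{1/\alpha}}=\frac{\pi\alpha\,v^{\alpha s-1}}{\sin\pi\alpha s}.$$
Apply this to (5.3); the double integral converges absolutely. Then rotate $\ell_\pm$ to the positive axis, as (3.7) permits. The result is
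$$\int_0^\infty f(-\rho)\rho^{s-1}d\rho=\frac{\lambda\sin\pi s}{\sin\pi\alpha s}\,m(s).\tag{5.5}$$

Define
$$I(s)=\frac1{2\pi i}\int f(x)x^{s-1}dx$$
over Hankel's contour, which comes from $-\infty$, circles $0$ counterclockwise, and returns to $-\infty$. By (5.4), $I$ is holomorphic in $\operatorname{Re}s<1/\alpha$. For integers $k\ge0$, $I(-k)$ is the $k$-th Taylor coefficient of $f$. For $0<\operatorname{Re}s<1/\alpha$, $I(s)$ equals $\pi^{-1}\sin\pi s$ times the left side of (5.5).

Euler's reflection formula now turns (5.5) into
$$\frac{m(s)}{m_0(s)}=\frac{I(s)}{I_0(s)},\qquad I_0(s)=\sqrt{\frac\lambda\alpha}\,\frac{\Lambda^s\,\Gamma(1-\alpha s)}{\Gamma(1-s)^2}.$$
The left side is holomorphic for $\operatorname{Re}s>0$, and the right side for $\operatorname{Re}s<1/2$. Together they define an entire function $Z$.

*Step 4: $Z\equiv1$.* By Stirling's formula, $\Gamma(\lambda s)/m_0(s)\to1$ as $s\to\infty$ in $\operatorname{Re}s\ge1/4$. So by (5.1), $Z$ is bounded in this half-plane, and $Z(s)\to1$ as $s\to+\infty$.

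For $\operatorname{Re}s\le1/4$ and $|s|$ large, give the circle in Hankel's contour the radius $(\lambda|s|)^\lambda$. Then (5.4) gives
$$|I(s)|\le C|s|^Ce^{\pi|\operatorname{Im}s|}(\lambda|s|)^{\lambda\operatorname{Re}s}e^{\lambda|s|}.$$
Hence $|Z(s)|\le\exp(C|s|\log|s|)$ there. Stirling's formula also gives
$$I_0(-y)\sim\lambda/\Gamma(1+\lambda y)\qquad(y\to+\infty),$$
so $Z$ grows at most polynomially on the negative axis.

Apply the Phragmén–Lindelöf principle in the two quadrants into which the real axis divides $\{\operatorname{Re}s<1/4\}$. It shows that $Z$ has polynomial growth in $\mathbb C$. Thus $Z$ is a polynomial, and its limit at $+\infty$ forces $Z\equiv1$.

Therefore $m=m_0$, and the Taylor coefficients of $f$ are $I_0(-k)$. That is, $f=E_\alpha$. ∎

## 6. Proof of Theorem 3

Let $\Sigma$ consist of the circle $|w|=r$ and both edges of all the cuts, oriented so that $\partial\mathcal A=\mathbb T-\Sigma$. Put
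$$C_n(\zeta)=\frac1{2\pi i}\int_\Sigma\frac{g_n\,dh}{h-\zeta}.$$
Let $\zeta$ range over a compact set disjoint from $h(\Sigma)$. The circle contributes $O(r^n)$. The cut at a corner contributes
$$\frac1{2\pi i}\int_0^{\log(1/r)}g_n(\omega e^{-t})\,\frac d{dt}\log\frac{ae^{-H_+(t)}-\zeta}{ae^{-H_-(t)}-\zeta}\,dt .$$

This vanishes at a nonsingular corner. At a singular corner, Lemma 9 and Cauchy's estimates show that the derivative of the logarithm is
$$\frac{a}{a-\zeta}\,2ib\lambda s\,t^{\lambda s-1}(1+o(1))\qquad(t\to0),$$
uniformly in $\zeta$. Replace $t$ by $t/n$, and use (3.7) and Proposition 10. The contribution becomes
$$n^{-\lambda s}\,\omega^n\frac a{a-\zeta}\Big(\frac{b\lambda s}\pi\,m_0(s)+o(1)\Big).$$
Since $b_j\lambda_js_jm_0(s_j)/\pi=c_j$, we obtain
$$C_n(\zeta)=n^{-\beta}\Big(\sum_{j\in J}\frac{c_ja_j\omega_j^n}{a_j-\zeta}+o(1)\Big).\tag{6.1}$$

*(a)* Let $K\subset G$ be compact. By (4.4), we can choose $r$ so that $\inf_{\mathcal A}|h|>\max_K|\varphi|$. Then $P_n=C_n\circ\varphi$ near $K$. Differentiate (6.1) and apply Lemma 7.

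*(b)* Let $z_*\in L$ be a non-corner point. The maps $\Phi$ and $\varphi$ continue conformally across $L$ near $z_*$, and $h$ is univalent in a disk about $\Phi(z_*)$. By (4.4), for $r$ close to $1$, $h$ stays away from $\varphi(z_*)$ on the part of $\mathcal A$ outside that disk.

Hence there is a disk $B$ about $z_*$ with two properties. The set $\varphi(\overline B)$ avoids $h(\Sigma)$. For $z\in B\cap G$, the only solution of $h(w)=\varphi(z)$ in $\mathcal A$ is $w=\Phi(z)$. The residue theorem gives
$$P_n=g_n\circ\Phi+C_n\circ\varphi\qquad\text{in }B\cap G .$$

Define a holomorphic function $e_n$ on all of $B$ by
$$P_n'-(C_n\circ\varphi)'=n\Phi^{n-1}\Phi'\,(1+e_n).$$
Use (3.6) in $B\cap G$, and use (3.5) and (6.1) in $B\cap\Omega$. In both regions,
$$|ne_n|\le C\,\big|1-|\Phi|\big|^{-1}.$$
Thus the subharmonic functions $|ne_n|^{1/2}$ have a common integrable majorant. By the sub-mean value inequality, they are uniformly bounded on a smaller disk. So $e_n=O(1/n)$ there, and (b) follows from (6.1). ∎

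## 7. Zeros: proofs of Theorem 1 and Corollary 4

The zeros lie in the convex hull of $\overline G$, and the $n$-th root of the leading coefficient of $p_n$ tends to $\gamma$. So the functions $n^{-1}\log|p_n|$ are precompact in $L^1_{\rm loc}(\mathbb C)$. If they converge almost everywhere to $U$ along a subsequence, then $\nu_n\to\frac1{2\pi}\Delta U$ along it. In $\Omega$ they converge to $\log|\Phi|$, by (3.5).

**Domains with a singular corner.** Every subsequence has a further subsequence on which each $\omega_j^n$ converges, so that $R_n\to R$. The quotient $R/\varphi'$ is a rational function of $\varphi$. It has a double pole at each $a_j$, $j\in J$, because $c_j\ne0$. Its numerator has degree at most $2|J|-2$. Hence $R\not\equiv0$, and $R$ has at most $2|J|-2$ zeros in $G$.

By Theorem 3(a), along this subsequence $n^{-1}\log|p_{n-1}|\to0$ in $G$ away from those zeros. So $\nu_{n-1}\to\mu$ along it. As the original subsequence was arbitrary, the full sequence converges to $\mu$. Hurwitz's theorem gives Corollary 4(i).

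By Theorem 3(b), near $z_*$ the equation $p_{n-1}=0$ reads
$$\Phi^ne^{v_n}=n^{-\beta-1},\qquad e^{v_n}=-\frac{\Phi'\,(1+o(1))}{\Phi R},$$
with $v_n$ holomorphic and uniformly bounded. Taking $\Phi_n=\Phi e^{v_n/n}$ proves (ii).

For the regular $q$-gon, $1/\alpha=q/(q-2)$ is not an integer when $q\ge5$, and $\beta=(q+2)/(q-2)$. By symmetry, $a_j=\omega_j=z_j$ and all the $c_j$ are equal. Summing over the roots of unity gives
$$R_n=c_1q\,\frac d{dz}\frac{\varphi^l}{1-\varphi^q}=c_1q\,\varphi'\,\frac{\varphi^{l-1}\big(l+(q-l)\varphi^q\big)}{(1-\varphi^q)^2}.$$
Hurwitz's theorem proves (iii).

**Domains without a singular corner.** Here $\varphi$ is analytic on $\overline G$. By [LSS], no subsequence of $\nu_n$ tends to $\mu$.

It remains to find the limit for polygons of this kind. The interior asymptotics needed are also contained in [MW]; we derive them from (4.5).

All angles are of the form $\pi/m_j$, and $\sum(1-1/m_j)=2$. This leaves exactly the polygons listed in Theorem 1. For each of them, the images of $G$ under the group generated by the $\sigma_i$ tile the plane, and $\varphi$ extends meromorphically to $\mathbb C$ by reflection. So $h(w)=1/\overline{\varphi(\Psi(1/\bar w))}$ is meromorphic in $0<|w|<1$.

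For $z\in G$, the solutions of $h(w)=\varphi(z)$ in this punctured disk are simple. They are the points
$$w_\sigma(z)=1/\overline{\Phi(\sigma z)},$$
where $\sigma$ runs over the orientation-reversing elements of the group. Move the contour in (4.5) to a small circle $|w|=r$ that avoids the poles of the integrand, and differentiate in $z$. The residues at poles of $h$ do not depend on $z$, so
$$P_n'(z)=\sum_{|w_\sigma(z)|>r}g_n'(w_\sigma(z))\,w_\sigma'(z)+O(r^n).\tag{7.1}$$

Let $g=\log|\Phi|$, extended by zero to $\overline G$. Consider the open half-plane bounded by the line through the $i$-th side and disjoint from $G$. There $g-g\circ\sigma_i$ is superharmonic, vanishes on the boundary and at infinity, and is positive on $\sigma_iG$. Hence it is positive throughout.

Starting from $\sigma z$, reflect repeatedly in a side line that separates the current point from $G$. Each step decreases the distance to $z$, and the orbit is discrete, so the process ends at $z$. Each step also strictly decreases $g$. The last point before $z$ is some $\sigma_iz$. Therefore $|w_\sigma(z)|$ can be maximal only when $\sigma$ is one of the $\sigma_i$.

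The harmonic functions $g\circ\sigma_i$ on $G$ are distinct, since each has boundary value zero only on its own side. So the maximizer is unique for almost every $z$. By (7.1) and (3.6),
$$n^{-1}\log|p_n|\to-\min_ig\circ\sigma_i\qquad\text{a.e. in }G.$$
This completes the proof of Theorem 1. ∎

## 8. Discrepancy for convex domains: proof of Theorem 5

Formula (1.1) was proved in Section 3. Let $S=S_n$ be the right-continuous function on $L$ with
$$dS=n(\tau_n-\mu),\qquad\int_LS\,|d\zeta|=0 .$$
Put $M=\sup|S|$. Then $M\le nD_n\le2M$.

The measures $\tau_n$ and $\nu_n$ have the same potential in $\Omega$. Let $k_n$ be the leading coefficient of $p_n$. Integration by parts gives
$$K_n(z):=-\int_L\frac{S(\zeta)\,d\zeta}{\zeta-z}=\log\frac{\gamma^np_n(z)}{k_n\Phi(z)^n},\qquad z\in\Omega .$$
By (1.1), $K_n\to\log(\Phi'/\gamma)$ in $\Omega$. This limit vanishes identically only for a disk. In all other cases $M\ge c$ for large $n$, which is the lower bound.

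Since $\arg\Phi'$ is bounded, (1.1) also gives a constant $C_1$ such that
$$|\operatorname{Im}K_n(z)|\le C\qquad\text{when }|\Phi(z)|\ge e^{C_1/n}.\tag{8.1}$$
Suppose that $M\to\infty$ along a subsequence. We derive a contradiction, passing to further subsequences as needed.

*First, $S/M\to0$ weak-$*$ in $L^\infty(L)$.* Let $S_\infty$ be a limit point. By (8.1), its Cauchy integral is real in $\Omega$, hence zero there. So $S_\infty d\zeta$ annihilates the polynomials and, by Walsh's approximation theorem, all powers $\varphi^k$, $k\ge0$. Thus $(S_\infty\circ\psi)\psi'$ belongs to the Hardy space $H^1$. Convexity makes $1/\psi'$ bounded. Hence $S_\infty\circ\psi$ is a real function in $H^1$, and so is constant. The normalization of $S$ forces $S_\infty=0$.

*Second, $S$ is nearly extremal on a long arc.* Fix a small $\varepsilon>0$. Since $dS\ge-n\,d\mu$, there is an arc $I$ with $\mu(I)=\varepsilon M/n$ on which $S$ has constant sign and $|S|\ge(1-2\varepsilon)M$. Indeed, take the arc following a nearly extremal positive value, or the arc preceding a nearly extremal negative one.

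Let $w_0$ be the midpoint of $\Phi(I)$, and put $z'=\Psi(w_0)$ and $z=\Psi(w_0e^{C_1/n})$. The map $\Psi$ extends quasiconformally to the plane, so it is quasisymmetric. As $M\to\infty$, it follows that
$$d:=|z-z'|=o(d'),\qquad d':=\operatorname{dist}(z,L\setminus I).$$

Let $\Theta$ be the interval of directions of rays from $z$ that meet $G$. Its length is less than $\pi$. Let $\zeta^-_\theta$ and $\zeta^+_\theta$ be the points where the ray of direction $\theta$ enters and leaves $G$. Then
$$\operatorname{Im}K_n(z)=\int_\Theta S(\zeta_\theta^-)\,d\theta-\int_\Theta S(\zeta_\theta^+)\,d\theta .\tag{8.2}$$

*Entry points.* Suppose $\zeta^-_\theta\notin I$. Let $\theta_1\in\Theta$ be such that $\theta$ lies between $\theta_1$ and the direction of $z'$. The ray $\theta$ meets the segment $[z',\zeta^-_{\theta_1}]\subset\overline G$. The meeting point is at distance at least $d'$ from $z$, and within $d$ of the ray $\theta_1$. Hence $|\theta-\theta_1|\le\arcsin(d/d')$.

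So every such $\theta$ is within $o(1)$ of an endpoint of $\Theta$. The first integral in (8.2) therefore has modulus at least $(|\Theta|-2\pi\varepsilon-o(1))M$.

*Exit points.* Fix a closed disk $B\subset G$. The directions of rays from $z$ that meet $B$ form an interval $\Theta_0$. Its length is at least some $\theta_0>0$ depending only on $B$ and $G$. We have
$$\int_{\Theta_0}S(\zeta^+_\theta)\,d\theta=\int_LS\,k_z\,|d\zeta|,$$
where $k_z(\zeta)$ is the arclength derivative of $\arg(\zeta-z)$ if $[z,\zeta]$ meets $B$, and is zero otherwise.

On the support of $k_z$ we have $|\zeta-z|\ge\operatorname{dist}(B,L)$. Along a subsequence on which $z$ converges, $k_z$ therefore converges boundedly almost everywhere. By the weak-$*$ convergence above, this integral is $o(M)$. So the second integral in (8.2) has modulus at most $(|\Theta|-\theta_0+o(1))M$.

Consequently $|\operatorname{Im}K_n(z)|\ge(\theta_0-2\pi\varepsilon-o(1))M$. For $\varepsilon<\theta_0/2\pi$ this contradicts (8.1). Hence $M=O(1)$, and $D_n\le C/n$. ∎

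## 9. Smooth domains without a limit distribution: proof of Theorem 6

Let $\mathcal X$ be the set of convex domains whose support function is $C^\infty$ and at $C^2$ distance less than $\varepsilon_0$ from the constant $1$. With the $C^\infty$ topology, $\mathcal X$ is a Baire space. Normalize $\varphi(0)=0$.

At each boundary point, a domain $G\in\mathcal X$ has an enclosing tangent disk of radius $1+O(\varepsilon_0)$, with center $O(\varepsilon_0)$. Comparison of Green functions gives $|\Phi'|\ge1-O(\varepsilon_0)$ and $|\varphi'|\le1+O(\varepsilon_0)$ on $L$. Fix $\varepsilon_0$ so small that the curvature is positive and $2|\Phi'|>|\varphi'|$ on $L$.

Domains with analytic boundary form a dense meagre subset of $\mathcal X$. For every other $G\in\mathcal X$, the map $\varphi$ does not continue analytically across all of $L$, because $\varphi'\neq0$ on $L$. By [LSS], a subsequence of $\nu_n$ then tends to $\mu$.

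Let $\mathcal U_m$ be the set of $G\in\mathcal X$ such that $\nu_n(\{|z|<1/2\})>1/3$ for some $n\ge m$. It is open, since $p_n$ depends continuously on $G$. It suffices to show that it is dense. Baire's theorem then gives a nonanalytic domain in $\bigcap_m\mathcal U_m$, for which $\nu_n$ has both $\mu$ and another limit point.

Let $G\in\mathcal X$ have analytic boundary. The function $\Xi=\Phi^2/\varphi$ has modulus $1$ on $L$. Its argument has positive derivative along $L$ and total increment $2\pi$. So $\Xi$ maps a neighborhood of $L$ conformally onto an annulus.

Fix $\rho<1$ close to $1$. Let $\zeta_1,\dots,\zeta_k$ be the solutions of $\Xi^k=\rho^k$ in this neighborhood, and put
$$Q_k(z)=\gamma^{2k}z^k\prod_{i=1}^k(z-\zeta_i).$$
The trapezoidal rule converges exponentially for analytic periodic functions. Hence, on a fixed neighborhood of $\overline\Omega$,
$$\sum_i\frac1{z-\zeta_i}=\frac k{2\pi i}\oint_{|\Xi|=\rho}\frac{\Xi'(\zeta)}{\Xi(\zeta)}\frac{d\zeta}{z-\zeta}+O\Big(\frac{e^{-ck}}{|z|^2}\Big)=k\Big(\frac{2\Phi'(z)}{\Phi(z)}-\frac1z\Big)+O\Big(\frac{e^{-ck}}{|z|^2}\Big).$$
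Integrating from infinity gives $Q_k^{1/2k}\to\Phi$ there. Thus the lemniscate domains $G_k=\{|Q_k|<1\}$ converge to $G$ in $\mathcal X$.

For every polynomial $V$ of degree at most $2k-2$,
$$\int_{G_k}V\,\overline{Q_k'}\,dA=\frac1{2i}\oint_{\partial G_k}V\,\overline{Q_k}\,dz=\frac1{2i}\oint_{\partial G_k}\frac V{Q_k}\,dz=0 .$$
So the Bergman polynomial of degree $2k-1$ of $G_k$ is a multiple of $Q_k'$, which has a zero of order $k-1$ at the origin. Hence $G_k\in\mathcal U_m$ for large $k$, and $\mathcal U_m$ is dense. ∎
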